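\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tE}{\tilde{\mathbb E}}
\newcommand{\vt}{\vartheta}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\const}{\mathrm{const}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}

\title[Uniqueness in symmetric convex domains]{Uniqueness of positive solutions in symmetric convex domains for an asymptotically sharp range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for $-\Delta u+\lambda u=u^p$ has exactly one positive solution in every smooth, uniformly convex domain of $\RR^n$ which is symmetric in the coordinate hyperplanes, for all $\lambda\ge0$ and all $1<p\le 1+\tau/n$. Here $\tau<4$ is arbitrary and $n$ is large in terms of $\tau$ only. The constant $4$ is optimal, since there are no solutions for $p\ge1+4/(n-2)$.

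No bound on the energy or on the Morse index is assumed. We combine pointwise a priori estimates with a comparison to the logarithmic Schr\"odinger equation, which reduces the possible concentration scales of a solution to the unique zero of a function of one variable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of the results}

Let $\Omega\subset\RR^n$, $n\ge2$, be a bounded domain, and let $\lambda\ge0$ and $p>1$. We study classical solutions of
\begin{equation}\label{eq}
-\Delta u+\lambda u=u^p,\quad u>0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega .
\end{equation}
When $\Omega$ is convex, minimization and the Pohozaev identity show that \eqref{eq} is solvable if and only if $(n-2)(p-1)<4$. A long-standing conjecture, for which we refer to Kawohl \cite{Kaw} and Dancer \cite{Dan88}, asserts that the solution is then unique. We consider it in the classical symmetric setting:
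\begin{equation}\label{dom}
\begin{gathered}
\Omega\text{ is convex, }\partial\Omega\text{ is smooth with positive principal curvatures,}\\
\text{and }\Omega\text{ is invariant under each reflection }x_i\mapsto-x_i .
\end{gathered}
\end{equation}

In balls, uniqueness follows from Gidas--Ni--Nirenberg \cite{GNN} and Kwong \cite{Kwo}. For $n=2$ and $\lambda=0$ the problem is understood. Symmetric domains were treated by Dancer \cite{Dan88} and Damascelli--Grossi--Pacella \cite{DGP}, and least energy solutions in convex domains by Lin \cite{Lin} and Brasco--Franzina \cite{BF}. The planar conjecture was recently proved by Chen--Luo--Peng--Zhong--Zhou \cite{CLPZZ} and Bartolucci--Cosentino--Dutta--Thizy \cite{BCDT}. These arguments are two-dimensional, and the case $n\ge3$ is left open in \cite{CLPZZ}.

For $n\ge3$, the results we know of beyond the ball are perturbative, even under \eqref{dom}. They cover domains close to a ball (Zou \cite{Zou}), exponents close to $1$ (\cite{Lin,DGP}), exponents close to the critical one (Grossi \cite{Gro}) and large $\lambda$ (Dancer \cite{Dan95}). The thresholds on $p$ and $\lambda$ come from compactness arguments and depend on the domain. It is also known that one solution exists for which $u^{-(p-1)/2}$ is convex, see Lee--V\'azquez \cite{LV} and Gallo--Mosconi--Squassina \cite{GMS}. For the limiting equation $-\Delta u=u\log u^2$, uniqueness and strong log-concavity in convex domains have just been obtained in \cite{LogA}; see also \cite{LogB}.

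Our main result gives a range of exponents which depends neither on $\Omega$ nor on $\lambda$.

\begin{theo}\label{main}
For every $\tau\in(0,4)$ there is $\varepsilon=\varepsilon(\tau)>0$ with the following property. Let $n\ge2$, let $\Omega\subset\RR^n$ be a bounded domain satisfying \eqref{dom}, let $\lambda\ge0$, and assume that
\[
1<p\le1+\min(\varepsilon,\tau/n).
\]
Then \eqref{eq} has exactly one solution $u$. It is nondegenerate, it has Morse index one, and the Hessian of $u^{-(p-1)/3}$ is positive definite in $\Omega$.
\end{theo}

For $n\ge\tau/\varepsilon$ the only restriction is $p\le1+\tau/n$. The conjecture therefore holds, under \eqref{dom}, on a proportion of the existence range which tends to one.

\begin{corol}
For every $\delta>0$ there is $n_0$ such that, for $n\ge n_0$, problem \eqref{eq} has exactly one solution whenever $\Omega$ satisfies \eqref{dom}, $\lambda\ge0$ and $0<p-1\le(1-\delta)\frac4{n-2}$.
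\end{corol}

\subsection{Strategy of the proof of Theorem \ref{main}}

We work with the probability measure $\mu$ proportional to $u^2dx$, and we use $p-1$ as a small parameter. Every estimate has to be uniform in the dimension. Section \ref{setting} fixes the notation, and Section \ref{tech} collects some integral identities and a constant rank lemma.

\medskip\noindent\textbf{Section \ref{log}: The logarithmic problem.}
The model profiles are the minimizers $\mu_t$ of a logarithmic functional, indexed by a scale $t>0$. We prove a sharp bound on the growth of their Fisher information. It shows that exactly one scale is compatible with \eqref{eq}.

\medskip\noindent\textbf{Sections \ref{pointwise} and \ref{wells}: Analysis of an arbitrary solution.}
A priori, $\mu$ may consist of several pieces which live at different scales or in different regions, some of them of very small mass. We replace each such piece by the solution of an auxiliary minimization problem. A pointwise lower bound on $-\partial_iu/(x_iu)$ then forces this solution to be close to a model profile. It follows that there is only one piece, and that $\mu$ satisfies dimension-free functional inequalities.

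\medskip\noindent\textbf{Sections \ref{second} and \ref{conclusion}: Comparison with a power concave solution.}
If $u^{-(p-1)/3}$ is convex, we improve this to an asymptotically sharp lower bound on the Hessian, valid outside a set of small measure. A Bochner identity then shows that any other solution equals $u$. A continuity argument in $p$ ends the proof.

\medskip
We close this introduction with two remarks.
\begin{itemize}
\item Theorem \ref{main} does not prove the whole conjecture. It does not cover nonsymmetric or nonsmooth domains, nor the exponents closest to the critical one. We do not compute $\varepsilon$, so in a fixed low dimension the statement only concerns $p$ near $1$, uniformly in $\Omega$ and $\lambda$.
\item The continuity method based on a constant rank theorem is that of \cite{KL,Lin,GMS}. Applying a Poincar\'e inequality to the derivatives of a function inside Bochner's formula is a device of Cordero-Erausquin--Fradelizi--Maurey \cite{CFM}; see also Fathi--Indrei--Ledoux \cite{FIL}.
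\end{itemize}

\section{Setting and notation}\label{setting}

We let $\beta=1-\tau/4$ and $\vt=(p-1)/4$, so that our assumption reads
\begin{equation}\label{sub}
n\vt\le1-\beta .
\end{equation}
A function is \emph{even} if it is even in each variable. We write $d$ for the distance to $\partial\Omega$ and $\lambda_1$ for the first Dirichlet eigenvalue of $\Omega$. Matrices carry the Hilbert--Schmidt norm and its inner product $A:B$. Measures are identified with their densities, and $\Ent(\rho|\sigma)=\int\log(\rho/\sigma)\,d\rho$.

Let $\cU$ be the set of even functions $v\in C^\infty(\Omega)\cap C^2(\overline\Omega)$ such that $v>0$ in $\Omega$, while $v=0$ and $\nabla v\ne0$ on $\partial\Omega$. To $v\in\cU$ we attach
\[
\mu=e^{-V}=\frac{v^2}{\int v^2},\quad Q=\nabla V,\quad H=D^2V,\quad L=-\Delta+Q\cdot\nabla,\quad \cH(V)=\Delta V-\frac{|Q|^2}2=-\frac{2\Delta v}v .
\]
We denote by $\E$ the integral against $\mu$ and by $\|\cdot\|$ the norm of $L^2(\mu)$. An index or a tilde on $v$ is carried over to all these objects. The operator $L$ is symmetric in $L^2(\mu)$, and
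\begin{equation}\label{LQ}
LQ=-\nabla\cH(V).
\end{equation}

Since $\partial\Omega$ has positive curvature, $H=2v^{-2}\nabla v\otimes\nabla v-2v^{-1}D^2v$ satisfies
\begin{equation}\label{bdry}
H\ge(c/d)\,\Id\quad\text{near }\partial\Omega,
\end{equation}
uniformly on $C^2$-compact subsets of $\cU$. We call $z\in C^\infty(\Omega)\cap C^1(\overline\Omega)$ \emph{regular} if $d\,|D^2z|$ is bounded. If $w\in C^\infty(\Omega)\cap C^2(\overline\Omega)$ vanishes on $\partial\Omega$, then $w/v$ is regular. In particular $V-V'$ is regular for $v,v'\in\cU$.

We call $f$ a \emph{test function} if $vf\in H^1_0(\Omega)$. For $\rho=f^2\mu$ we let $I(\rho)=4\int|\nabla\sqrt\rho|^2dx$. An integration by parts gives
\begin{equation}\label{gs}
I(\rho|\mu):=4\,\E|\nabla f|^2=I(\rho)-2\int\cH(V)\,d\rho .
\end{equation}
We also need Picone's inequality. Let $J$ be smooth, odd in $x_i$ and positive for $x_i>0$, with $LJ/J$ bounded from below. Then
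\begin{equation}\label{picone}
\E|\nabla\psi|^2\ge\E\,\frac{LJ}J\,\psi^2\quad\text{for every test function $\psi$ which is odd in }x_i .
\end{equation}

Let now $u$ solve \eqref{eq}. By \cite{GNN} and Hopf's lemma, $u\in\cU$ and $Q_i>0$ for $x_i>0$. We let
\[
\gamma=(p-1)u^{p-1},\qquad q=\sqrt\vt\,Q,\qquad\Lambda=4\vt\lambda .
\]
The equation becomes $\cH(V)=\gamma/(2\vt)-2\lambda$. Hence
\begin{equation}\label{basic}
\nabla\gamma=-2\vt\gamma Q,\qquad LQ=\gamma Q,\qquad2\vt\Delta V=|q|^2+\gamma-\Lambda,\qquad2\vt LV=|q|^2-\gamma+\Lambda .
\end{equation}
Testing the last identity with $f^2$ gives $\E(|q|^2-\gamma)f^2\le4\sqrt\vt\,\E fq\cdot\nabla f$, and so
\begin{equation}\label{hardy}
\E|q|^2f^2\le2\,\E\gamma f^2+16\vt\,\E|\nabla f|^2
\end{equation}
for every test function $f$. By \eqref{picone} with $J=Q_i$,
\begin{equation}\label{odd}
\E\gamma\psi^2\le\E|\nabla\psi|^2\quad\text{if $\psi$ is odd in some }x_i .
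\end{equation}

\section{The logarithmic problem}\label{log}

For $t>0$ we minimize $\frac12I(v^2)-t\int v^2\log v^2$ among even $v\in H^1_0(\Omega)$ with $\int v^2=1$. The direct method gives a nonnegative minimizer $v_t$. It belongs to $\cU$ by Schauder theory and by V\'azquez's form of the strong maximum principle and of Hopf's lemma \cite{Vaz}. It satisfies
\begin{equation}\label{logeq}
\cH(V_t)=-tV_t+\const .
\end{equation}
The uniqueness and the Hessian bound below are contained in \cite{LogA}. We include their short proofs.

\begin{prop}\label{proplog}
The minimizer $v_t$ is unique, and $H_t\ge t\,\Id$. The function $I(t):=I(\mu_t)$ is continuous, $I(t)\ge4\lambda_1=I(0+)$, and $t\mapsto I(t)-nt$ is nonincreasing.
\end{prop}

\begin{proof}
We drop the index $t$ when possible.

\textbf{Step 1: The Hessian bound.} By \eqref{LQ} we have $LQ=tQ$, hence $LH=tH-H^2$. The matrix $k=(t\,\Id-H)_+$ has compact support by \eqref{bdry}. By \eqref{proj},
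\[
\E|\nabla k|^2\le-\E\,k:LH=-\E\tr(k^2H).
\]
Thus $\delta k=0$ by \eqref{hodge}, and $\E\tr k=\E\,\delta k\cdot x=0$. So $H\ge t\,\Id$. The Brascamp--Lieb and Bakry--\'Emery inequalities \cite{BL,BE} now give, for functions $f$ and probability densities $\rho$,
\begin{equation}\label{BLBE}
t\,\E_t(f-\E_tf)^2\le\E_t|\nabla f|^2,\qquad2t\Ent(\rho|\mu_t)\le I(\rho|\mu_t).
\end{equation}

\textbf{Step 2: Uniqueness.} If $V'$ comes from a second minimizer and $z=V-V'$, then \eqref{two} holds with $\Theta=tz+\const$. Since $H'\ge t\,\Id$, we get $D^2z=0$. As $z$ is even, it is constant, hence zero. By compactness, $t\mapsto v_t$ is then continuous in $C^2(\overline\Omega)$. Clearly $I(t)\ge4\lambda_1$. Comparing with the first eigenfunction, and using $\int v^2\log v^2\le\int|\nabla v|^2+C(n)$, we get $I(0+)=4\lambda_1$.

\textbf{Step 3: Monotonicity.} Fix $\Omega$ and $t$, and let $s\to0^+$. Put $z=V_t-V_{t+s}$, $r=\nabla z$ and $\bar z=z-\E z$. Then $z\to0$ in $C^1(\overline\Omega)$, and \eqref{two} gives
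\[
(L-t)\bar z=-s(V-\E V)+e,\qquad e=s\bar z+\tfrac12\big(|r|^2-\E|r|^2\big),\qquad\|e\|=o(\|r\|).
\]
Let $X=\|Lz\|^2-t\|r\|^2$. Since $\E r=0$, \eqref{bochner} and \eqref{BLBE} give $X\ge\|D^2z\|^2\ge t\|r\|^2$. In particular $2t\|r\|^2\le\|Lz\|^2\le2X$. We test the equation with $Lz$ and use $\E\,VLz=\E\Delta z$:
\[
X=-s\,\E\Delta z+o(X)\le s\sqrt{nX}+o(X).
\]
Thus $X\le(n+o(1))s^2$. Next we test with $\bar z$ and use $\|r\|^2\le\|\bar z\|\,\|Lz\|$:
\[
-s\,\E\bar zV+o(s^2)=\|r\|^2-t\|\bar z\|^2\le\frac{\|r\|^2}{\|Lz\|^2}\,X\le\frac X{2t}.
\]
Let $S(t)=\E_tV_t$. We have $\E e^z=1$ and $S(t+s)=\E e^z(V-z)$, so $S(t)-S(t+s)=-\E\bar zV+o(s)$. By minimality of $v_{t+s}$,
\[
I(t+s)-I(t)\le2(t+s)\big(S(t)-S(t+s)\big)\le(n+o(1))s .
\]
Since $I$ is continuous, this proves the last assertion.
\end{proof}

By Proposition \ref{proplog} and \eqref{sub}, all the difference quotients of $t\mapsto\vt(I(t)+4\lambda)-t$ are at most $-\beta$. This function has a unique zero $t_*$, and $\beta t_*\le4\vt(\lambda_1+\lambda)\le t_*$. Under dilations, each of $t,\gamma,\lambda,\lambda_1$ and $I$ scales like the inverse of a squared length. \emph{From now on we dilate $\Omega$ so that $t_*=1$.} Then
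\begin{equation}\label{scale}
\beta\le4\vt(\lambda_1+\lambda)\le1,\qquad\beta|t-1|\le\big|\vt(I(t)+4\lambda)-t\big|\quad\text{for all }t>0 .
\end{equation}
In particular, \eqref{gs} shows that for any solution of \eqref{eq} and any test function,
\begin{equation}\label{weight}
\beta\,\E f^2\le\E\gamma f^2+4\vt\,\E|\nabla f|^2 .
\end{equation}

The following stability statement does not use the normalization $t_*=1$.

\begin{lemma}\label{compare}
Let $v\in\cU$. Assume that $\|\nabla(\cH(V)+V)\|\le K$, and that $\|\psi\|^2\le P\|\nabla\psi\|^2$ for all test functions which are odd in some variable. Let $R=PK$. Then, with an absolute constant $C$,
\[
I(\mu|\mu_1)\le R^2,\qquad\Ent(\mu|\mu_1)\le R^2/2,\qquad|I(\mu)-I(1)|\le C(\sqrt nR+R^2).
\]
\end{lemma}

\begin{proof}
Let $z=V-V_1$ and $r=\nabla z$. By \eqref{logeq}, the identity \eqref{two} holds with $\Theta=z-(\cH(V)+V)+\const$. As $H_1\ge\Id$, it gives $\|D^2z\|^2\le K\|r\|$. Since $r_i$ is odd in $x_i$, we also have $\|r\|^2\le P\|D^2z\|^2$. This proves the first bound, and the second follows from \eqref{BLBE}.

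By \eqref{gs} and \eqref{logeq},
\[
I(\mu)-I(1)=I(\mu|\mu_1)-2(\E V_1-\E_1V_1).
\]
Since $\mu_1$ is log-concave, a theorem of Fradelizi--Madiman--Wang \cite{FMW} gives
\[
\log\E_1e^{a(V_1-\E_1V_1)}\le n\big(-a-\log(1-a)\big)\le na^2\quad\text{for }|a|\le\tfrac12 .
\]
By the entropy inequality, $|\E V_1-\E_1V_1|\le R^2/(2a)+na$ for $0<a\le\frac12$. We optimize in $a$.
\end{proof}

\section{Pointwise estimates}\label{pointwise}

In Sections \ref{pointwise} to \ref{second} we consider a sequence of data $(n,\Omega,\lambda,p)$ satisfying \eqref{dom}, \eqref{sub} and $t_*=1$, with $\vt\to0$. We also consider an arbitrary sequence of solutions $u$ of \eqref{eq}. The index of the sequence is omitted. Statements are meant for large indices, $o(1)$ refers to the sequence, and the constants $c,C>0$ do not depend on the index.

\begin{lemma}\label{sup}
We have $\gamma\le C\vt^{-2}$ in $\Omega$.
\end{lemma}

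\begin{proof}
We use Bernstein's method. Let $y=|q|^2$. By \eqref{basic}, \eqref{sub} and $\Lambda\le1$,
\[
-Ly=2\vt|H|^2-2\gamma y\ge\frac{(y+\gamma-\Lambda)^2}{2n\vt}-\frac{(y+\gamma)^2}2\ge\frac\beta4y^2-C .
\]
Let $R_0=d(0)$. By symmetry and convexity, $\Omega$ lies in a slab of width $2R_0$. Thus $\lambda_1\ge\pi^2/(4R_0^2)$, and $R_0\ge\pi\sqrt\vt$ by \eqref{scale}.

Let $\eta=1-|x|^2/\vt$, and let $m$ be the maximum of $\eta^2y$ on $\{|x|\le\sqrt\vt\}$. At a maximum point, $-\eta^2Ly\le y\,(L(\eta^2)+8|\nabla\eta|^2)$. Hence
\[
\frac\beta4m^2\le C+Cm\big(\vt^{-2}+\vt^{-1}\sqrt m\big),
\]
and $m\le C\vt^{-2}$. On the ball $\{|x|\le\sqrt\vt/2\}$ we thus have $|Q|\le C\vt^{-3/2}$, and then $\gamma\ge c\gamma(0)$ by \eqref{basic}. Averaging $\gamma\le1+2\vt\Delta V$ over this ball gives $\gamma(0)\le Cn/\vt$. Finally, $\gamma$ is maximal at the origin.
\end{proof}

The next estimate is a quantitative form of the monotonicity of $u$.

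\begin{prop}\label{slope}
For every $i$ we have $Q_i/x_i\ge c\min(\gamma,\gamma^{9/10})$ in $\Omega$.
\end{prop}

\begin{proof}
We first build a barrier, with a heat kernel estimate of the kind used in \cite{vdBC}. The Dirichlet heat kernel of $\Omega$ at time $s$ is bounded by the Gaussian kernel, and also by $(2\pi s)^{-n/2}e^{-\lambda_1s/2}$. Integrating the geometric mean of these bounds gives $e^{s\Delta}1\le2^ne^{-\lambda_1s/4}$. Therefore
\[
B=1+\frac{\lambda_1}8\int_0^\infty e^{\lambda_1s/8}\,e^{s\Delta}1\,ds
\]
satisfies $1\le B\le1+2^n$ and $-\Delta B=\frac{\lambda_1}8B$, with $B=1$ on $\partial\Omega$. By \cite{GNN} applied to $B-1$, it is even and nonincreasing in each $|x_i|$.

Let $\Psi=\Psi_1+\Psi_2$, where $\Psi_1=B^{4\vt}/\gamma$ and $\Psi_2=\gamma^{-9/10}$. Up to constant factors, these are concave powers of $B/u$ and of $1/u$. Since $L(g/u)=u^{-1}(-\Delta+\lambda-u^{p-1})g$, we get from \eqref{scale} that $L\Psi_1\ge(\beta/8-\gamma)\Psi_1$ and $L\Psi_2\ge-\frac9{10}\gamma\Psi_2$. Hence
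\begin{equation}\label{barrier}
(L+\gamma)\Psi\ge\frac\beta{8\gamma}+\frac{\gamma^{1/10}}{10}\ge c .
\end{equation}

The function $h=Q_i/x_i$ is smooth and even. It is positive, by Hopf's lemma on $\{x_i=0\}$. It tends to $+\infty$ at $\partial\Omega$, because $-\partial_iu/x_i$ is continuous on $\overline\Omega$ and, by \eqref{dom}, positive on $\partial\Omega$. By \eqref{basic},
\[
Lh=(\gamma-h)h+2\,\frac{\partial_ih}{x_i},\qquad\frac{\partial_i\Psi}{x_i}\le2\vt h\Psi .
\]
Consider a minimum point of $h\Psi$. There we have $L(h\Psi)\le0$, $\nabla h\cdot\nabla\Psi\le0$ and $\partial_i(h\Psi)/x_i\ge0$, the last quotient being $\partial_{ii}(h\Psi)$ if $x_i=0$. Thus
\[
0\ge\Psi Lh+hL\Psi\ge h\big[(L+\gamma)\Psi-(1+4\vt)h\Psi\big].
\]
By \eqref{barrier}, $h\Psi\ge c$ in $\Omega$. It remains to note that $B^{4\vt}\le C$ by \eqref{sub}.
\end{proof}

\section{Asymptotic analysis of an arbitrary solution}\label{wells}

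The goal of this section is the following description of $\mu$. We let
\[
W_t=\frac1{2\vt}\Big(\frac\gamma t-1-\log\frac\gamma t\Big)\ge0,\qquad W=W_1,
\]
so that $\cH(V)+V=W+\const$ and $\nabla W=(1-\gamma)Q$.

\begin{prop}\label{structure}
Every sequence of solutions has the following properties.
\begin{enumerate}
\item[(i)] $\E(1+\gamma)(\gamma-1)^2+\E|\nabla\gamma|^2\le C\vt$.
\item[(ii)] $\E_1|V-V_1|+\E_1W+|\E_1\cH(V)-\frac12I(1)|\le C$. For any sequence of sets $Z$, $\mu(Z)\to0$ if and only if $\mu_1(Z)\to0$.
\item[(iii)] If $\mu(Z)\to0$, then $\E\one_Z(1+\gamma)f^2\le o(1)\,(\E|\nabla f|^2+\E\gamma f^2)$ uniformly in the test function $f$.
\item[(iv)] $\E(1+\gamma)(f-\E f)^2\le C\,\E|\nabla f|^2$ for all test functions $f$.
\end{enumerate}
\end{prop}

We start with the replacement argument. Let $\varphi\ge0$ be a smooth function on $\RR$ whose derivative has compact support, and let $\theta=\|\varphi'\|_\infty+\|\varphi''\|_\infty$. For probability densities $\rho$ with $\sqrt\rho\in H_0^1(\Omega)$ we let
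\[
\mathcal C_{t,\varphi}(\rho)=\frac1{2t}I(\rho|\mu)+\int W_t\,d\rho+\int\varphi\Big(\log\frac\rho\mu\Big)d\rho .
\]

\begin{lemma}\label{replace}
Assume either that $\varphi=0$, or that $t=1$ and $\theta\to0$. Assume also that $\inf\mathcal C_{t,\varphi}\le K$. Then $|t-1|\le C\sqrt\vt$, and $\mathcal C_{t,\varphi}$ has a minimizer $\rho$ with $\Ent(\rho|\mu_t)\le C$. The constant $C$ depends only on $\beta$ and $K$.
\end{lemma}

\begin{proof}
Outside the set $G=\{t/2\le\gamma\le2t\}$ we have $W_t\ge c/\vt$. So $G$ is not empty, and $T:=\max(1,t)\le C\vt^{-2}$ by Lemma \ref{sup}. In Steps 1 to 3 we work in $\sqrt t\,\Omega$, where the level $t$ becomes $1$. Proposition \ref{slope} then gives
\begin{equation}\label{slopeG}
Q_i/x_i\ge c\,T^{-1/10}\quad\text{in }G .
\end{equation}

\textbf{Step 1: A monotone minimizer.} By \eqref{gs}, for $\rho=w^2$ the functional equals, up to a constant,
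\[
\int\big(2|\nabla w|^2+F(V,w)\big)dx,\qquad F(V,w)=w^2\big(V+\varphi(V+\log w^2)\big).
\]
It has a nonnegative minimizer on the unit sphere of $L^2$. Let $\Phi=\varphi+\varphi'$. The function $\partial_wF=2w\,(V+\Phi(V+\log w^2))$ is increasing in $V$, and $V$ is even and increasing in each $|x_i|$. By the layer cake formula and the P\'olya--Szeg\H o inequality, Steiner symmetrization in a coordinate direction does not increase the functional. We thus obtain a minimizer $\tilde v$ which is even and nonincreasing in each $|x_i|$. It solves
\[
-2\Delta\tilde v+\big(V+\Phi(V+\log\tilde v^2)\big)\tilde v=\const\cdot\tilde v .
\]
Since $V=O(|\log d|)$ near $\partial\Omega$, elliptic regularity and Hopf's lemma give $\tilde v\in\cU$. We let $\rho=\tilde\mu$ and write the equation as
\begin{equation}\label{tildeeq}
\cH(\tilde V)=-V-\Phi(V-\tilde V)+\const=\cH(V)-W-\Phi(V-\tilde V)+a .
\end{equation}
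Integrating against $\rho$ and using \eqref{gs}, we find $a=\frac12I(\rho|\mu)+\tE W+\tE\Phi\le K+\theta$.

\textbf{Step 2: A Poincar\'e inequality for odd functions.} By \eqref{LQ} and \eqref{tildeeq},
\[
\tilde L\tilde Q_i=(1+\Phi')Q_i-\Phi'\tilde Q_i .
\]
As $\tilde Q_i\ge0$ for $x_i>0$, this equation forces $\tilde Q_i>0$ there. Let $\psi$ be a test function which is odd in $x_i$. We apply \eqref{picone} for $\tilde v$, with $J=\tilde Q_i$ and with $J=x_i$, and we add the results:
\[
2\,\tE|\nabla\psi|^2\ge\tE\Big(\frac{Q_i}{2\tilde Q_i}+\frac{\tilde Q_i}{x_i}-\theta\Big)\psi^2\ge\tE\Big(\sqrt{Q_i/x_i}-\theta\Big)\psi^2 .
\]
With \eqref{slopeG}, this controls $\psi$ in $G$. On the other hand, \eqref{gs} gives
\[
0\le\tfrac12I(\psi^2\rho|\mu)=2\,\tE|\nabla\psi|^2+\tE\big(\cH(\tilde V)-\cH(V)\big)\psi^2 .
\]
By \eqref{tildeeq} we get $\tE W\psi^2\le2\,\tE|\nabla\psi|^2+C\,\tE\psi^2$, hence $\tE\one_{\Omega\setminus G}\psi^2\le C\vt\,\tE(|\nabla\psi|^2+\psi^2)$. In both cases of the statement $\theta T^{1/20}\to0$, and therefore
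\[
\tE\psi^2\le C\,T^{1/20}\,\tE|\nabla\psi|^2 .
\]

\textbf{Step 3: Comparison with the model.} By \eqref{tildeeq},
\[
\tE|\nabla(\cH(\tilde V)+\tilde V)|^2\le4I(\rho|\mu)\le8K .
\]
So Lemma \ref{compare} applies to $\tilde v$, with $R=CT^{1/20}\le C\vt^{-1/10}$. Since $\tE W\le K$, Jensen's inequality gives $\tE\gamma=1+O(\sqrt\vt)$. By \eqref{gs},
\[
\vt(I(\rho)+4\lambda)=\tE\gamma+\vt I(\rho|\mu)=1+O(\sqrt\vt).
\]

\textbf{Step 4: Conclusion.} We scale back. Step 3, Lemma \ref{compare} and \eqref{scale} give
\[
\beta|t-1|\le\big|\vt(I(t)+4\lambda)-t\big|\le C\sqrt\vt\,T^{1/20}\,t=o(t).
\]
Hence $T\le2$ and $R\le C$, and both assertions follow.
\end{proof}

We now let $Y=\vt^{-1/2}\log\gamma$, so that $|\nabla Y|=2|q|$.

\begin{lemma}\label{level}
For all $K,\eta>0$ there is $M$ such that every test function with $\E|\nabla f|^2\le K\,\E\gamma f^2$ satisfies $\E\one_{\{|Y|>M\}}\gamma f^2\le\eta\,\E\gamma f^2$.
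\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(-1,1)$ with $\sum_{m\in\mathbb Z}\chi(\cdot-m)^2=1$, and let $f_m=\chi(Y-m)f$. By \eqref{hardy},
\[
\sum_m\E|\nabla f_m|^2\le\E|\nabla f|^2+C\,\E|q|^2f^2\le K'\,\E\gamma f^2 .
\]
The indices $m$ with $\E|\nabla f_m|^2>(K'/\eta)\,\E\gamma f_m^2$ carry at most a fraction $\eta$ of $\E\gamma f^2$. Let $m$ be any other index with $f_m\not\equiv0$, and let $t=e^{m\sqrt\vt}$. Then $\mathcal C_{t,0}(f_m^2\mu/\E f_m^2)\le C(K,\eta)$. By Lemma \ref{replace}, $|m|$ is bounded in terms of $\beta$, $K$ and $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{structure}]
\textbf{Step 1: Proof of (i).} Lemma \ref{level} with $K=1$ and $\eta=1/2$ gives $M$ such that every test function satisfies
\begin{equation}\label{local}
\E\gamma f^2\le\E|\nabla f|^2+2\,\E\one_{\{|Y|\le M\}}\gamma f^2 .
\end{equation}
By \eqref{basic} and \eqref{hardy},
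\[
\E|\nabla\gamma|^2=4\vt\,\E|q|^2\gamma^2\le C\vt\,\E\gamma^3\le C\vt\big(\E\gamma(\gamma-1)^2+\E\gamma\big).
\]
With $f=\gamma-1$ in \eqref{local}, we get $\E\gamma(\gamma-1)^2+\E|\nabla\gamma|^2\le C\vt\,\E\gamma$. By \eqref{weight}, also $\E(\gamma-1)^2\le C\vt\,\E\gamma$. Hence $\E\gamma\to1$, and (i) follows.

\textbf{Step 2: Proof of (ii).} By (i) and \eqref{hardy}, $\|\nabla W\|^2=\vt^{-1}\E|q|^2(\gamma-1)^2\le C$. Then \eqref{local} and \eqref{weight} give $\|W\|\le C$. By \eqref{odd} and \eqref{weight}, Lemma \ref{compare} applies to $u$ with $R\le C$.

Let $z=V-V_1$ and $r=\nabla z$. We have shown that $\|r\|\le C$ and $-\E z=\Ent(\mu|\mu_1)\le C$. Since $\E e^z=1$, we get $\E|z|\le C$. By \eqref{two},
\[
Lz=\tfrac12|r|^2+z-W+a
\]
for some constant $a$, and integration gives $|a|\le C$. As $L_1z=Lz-|r|^2$, integration against $\mu_1$ gives
\[
\tfrac12\E_1|r|^2+\E_1W=\E_1z+a .
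\]
For some fixed $M'$ we have $\mu(|z|\le M')\ge\frac12$, hence $\mu_1(|z|\le M')\ge\frac12e^{-M'}$. By \eqref{BLBE}, $|\E_1z|\le C+C(\E_1|r|^2)^{1/2}$. We conclude that
\begin{equation}\label{under1}
\E_1z^2+\E_1|r|^2+\E_1W\le C .
\end{equation}
By \eqref{gs}, $\E_1\cH(V)=\frac12(I(1)-\E_1|r|^2)$. Finally, $z=\log(\mu_1/\mu)$ is bounded in $L^1(\mu)$ and in $L^1(\mu_1)$, which gives the assertion about sets.

\textbf{Step 3: Proof of (iii).} We first bound $\E\one_Z\gamma f^2$. Suppose that the bound fails. Along a subsequence, there are then $\eta>0$ and test functions with
\[
\E\gamma f^2=1,\qquad\E|\nabla f|^2\le1/\eta,\qquad\E\one_Z\gamma f^2\ge\eta .
\]
We multiply $f$ by a fixed cut-off function of $Y$. By Lemma \ref{level} and \eqref{hardy}, we obtain $g$ supported in $\{|Y|\le C\}$, with $\E g^2\le2$, $\E|\nabla g|^2\le C$ and $\E\one_Zg^2\ge\eta/4$.

Let $b=\mu(Z)^{-1/4}\to\infty$ and $g_1=(|g|-b)_+$. Since $b^2\mu(Z)\to0$, we have $\E g_1^2\ge\eta/10$. So $\rho_0=g_1^2\mu/\E g_1^2$ satisfies $\mathcal C_{1,0}(\rho_0)\le K$ for some fixed $K$. It is carried by a set of $\mu$-measure at most $2/b^2$, and so $\rho_0(\{\rho_0\le b\mu\})\le2/b$.

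Let $\ell=\frac12\log b$ and $\varphi(s)=4K\varphi_0(s/\ell)$. Here $\varphi_0$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $\theta\to0$ and $\mathcal C_{1,\varphi}(\rho_0)\le2K$. Let $\rho$ be the minimizer given by Lemma \ref{replace}, and let $Z'=\{\rho>e^\ell\mu\}$. Since $\varphi(\log(\rho/\mu))=4K$ outside $Z'$, we have $\rho(Z')\ge\frac12$. But $\mu(Z')\le e^{-\ell}$, so $\mu_1(Z')\to0$ by (ii). This contradicts $\Ent(\rho|\mu_1)\le C$.

It remains to bound $\E\one_{\{\gamma<1/4\}}f^2$. We apply \eqref{weight} to $\varphi_0(4\gamma)f$:
\[
\E\one_{\{\gamma<1/4\}}f^2\le C\,\E\one_{\{\gamma<1/2\}}\gamma f^2+C\vt\,\E|\nabla f|^2+C\vt^2\,\E|q|^2f^2 .
\]
By (i), $\mu(\gamma<1/2)\to0$. We conclude with the bound just proved and with \eqref{hardy}.

\textbf{Step 4: Proof of (iv).} By \eqref{weight} and (i), it is enough to prove $\E\gamma f^2\le C\,\E|\nabla f|^2$ when $f\ge0$ and $\mu_1(f=0)\ge\frac12$. Indeed, we can subtract a median and treat the positive and negative parts separately.

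Suppose that $\E\gamma f^2=1$ and $\E|\nabla f|^2\to0$ for such functions. For fixed $M\ge1$, let $g=\min(f,1)\,\varphi_0(z/M)$, with $z$ as in Step 2. By \eqref{under1},
\[
\E_1|\nabla g|^2\le2e^{2M}\,\E|\nabla f|^2+CM^{-2}.
\]
By \eqref{BLBE} and \eqref{under1}, $\E_1\min(f,1)^2\le o(1)+CM^{-2}$. So $f\to0$ in $\mu_1$-probability, and then in $\mu$-probability by (ii). Now (iii) gives $\E\gamma f^2\to0$, a contradiction.
\end{proof}

\section{Second-order estimates on power concave solutions}\label{second}

We call a solution \emph{power concave} if $u^{-(p-1)/3}$ is convex, that is, if $H+\frac23q\otimes q\ge0$. We let $A=H+q\otimes q$, so that such a solution satisfies
\begin{equation}\label{Apos}
A\ge\tfrac13q\otimes q .
\end{equation}

\begin{prop}\label{hessian}
For a sequence of power concave solutions we have $\gamma\le C$ in $\Omega$. Moreover, for every $\eta>0$, the $\mu$-measure of the set where $A$ has an eigenvalue smaller than $1-\eta$ tends to zero.
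\end{prop}

\begin{proof}
\textbf{Step 1: Two preliminary bounds.} The function $w=\gamma^{-1/2}$ is a multiple of $e^{\vt V}$, and $D^2w=\vt wA\ge0$. So $w-w(0)\le x\cdot\nabla w$. An integration by parts gives $\E\,x\cdot\nabla w=\frac{n\vt}{1-\vt}\E w$. By \eqref{sub} and Proposition \ref{structure}(i), $w(0)\ge c$. Hence $\gamma\le C$.

Next we test the last identity of \eqref{basic} with $\phi(|q|^2)$, where $\phi(y)=(1+y)^{1/4}$. The boundary flux is $O(d^{1/2})$ and does not contribute. Since $A\ge0$, we have $H(q,q)\le|q|^2\tr A-|q|^4=|q|^2\Delta V$. Therefore
\[
\E(|q|^2-\gamma)\phi\le4\vt\,\E\phi'H(q,q)\le\tfrac12\E(|q|^2+\gamma)\phi .
\]
Since $\E|q|^2\le\E\gamma\le C$, we get
\begin{equation}\label{UI}
\E|q|^{5/2}\le C .
\end{equation}

\textbf{Step 2: An integral inequality.} Fix $\kappa\in(\frac12,1)$ and let $k=(\kappa\,\Id-A)_+$. This matrix has compact support, and $0\le k\le\Id$. If $\xi$ is the projection of $q$ on the range of $k$, then \eqref{Apos} gives $\frac13|\xi|^4\le A(\xi,\xi)\le|\xi|^2$. Thus $g:=k(q,q)$ satisfies $0\le g\le3$. We let
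\[
N^2=\E|\nabla k|^2+\E\tr(k^2A).
\]
Differentiating $LQ=\gamma Q$ gives $LH=\gamma H-H^2-2\gamma\,q\otimes q$. Also $L(q\otimes q)=2\gamma\,q\otimes q-2\vt H^2$. With $\sigma=1+2\vt$, we thus have $LA=\gamma H-\sigma H^2$. Using $kA=\kappa k-k^2$, we compute
\[
-k:LA=(\sigma\kappa-\gamma)\tr(kA)-\sigma\tr(k^2A)+2\sigma|kq|^2+\big(\gamma+\sigma|q|^2-2\sigma\kappa\big)g .
\]
Here $0\le\tr(kA)\le n$. Parts (i) and (iii) of Proposition \ref{structure}, with $f=(\gamma-1)/\sqrt\vt$, give $\mu(\gamma<\sigma\kappa)=o(\vt)$. So the integral of the first term is at most $o(1)$. By \eqref{proj} and Proposition \ref{structure}(i),
\begin{equation}\label{Nineq}
N^2\le2\sigma\|kq\|^2+\sigma T+6(1-\kappa)+o(1),\qquad T=\E(|q|^2-\gamma+\Lambda)g .
\end{equation}
Since $H\le A$, \eqref{hodge} gives $\|\delta k\|\le N$. As $kQ=\delta k+\dv k$, \eqref{symdiv} and \eqref{sub} give
\begin{equation}\label{kq}
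2\sigma\|kq\|^2\le2\sigma\vt\Big(1+\sqrt{\tfrac{n+1}2}\Big)^2N^2\le(1-\beta+o(1))N^2 .
\end{equation}

\textbf{Step 3: The term $T$.} Let $R=\vt^{-1/12}$ and $\chi=\varphi_0(|q|^2/R^2)$, with $\varphi_0$ as in Section \ref{wells}. By \eqref{basic} and \eqref{UI},
\[
T=2\vt\,\E\,Q\cdot\nabla(\chi g)+O(R^{-1/2}).
\]
We have
\[
2\vt\,Q\cdot\nabla(\chi g)=4\vt R^{-2}\varphi_0'\,g\,H(q,q)+2\sqrt\vt\,\chi\,(q\cdot\nabla k)(q,q)+4\vt\chi\,k(q,Hq).
\]
By \eqref{basic} and $A\ge0$, $\vt|H(q,q)|\le C|q|^2(1+|q|^2)$. So the first term is bounded by $C|q|^2\one_{\{|q|\ge R\}}$, whose integral is $O(R^{-1/2})$. The second is bounded by $C\sqrt\vt R^3|\nabla k|$. The third is bounded by $C\vt R^2$, because $k(q,Hq)=(kA)(q,q)-|q|^2g$. Hence $|T|\le o(1)(1+N)$. With \eqref{Nineq} and \eqref{kq},
\[
\limsup N^2\le6(1-\kappa)/\beta .
\]

\textbf{Step 4: Conclusion.} Let $\bar k=\E k$. By Proposition \ref{structure}(iv), $\|k-\bar k\|\le CN$ and
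\[
|\bar k|^2=\E\,\delta k\cdot\bar kx\le N\|\bar kx\|\le CN|\bar k| .
\]
So $\limsup\|k\|^2\le C(1-\kappa)$, with $C$ independent of $\kappa$. If $\kappa>1-\eta/2$, then $|k|\ge\eta/2$ on the set in the statement. We let $\kappa\to1$.
\end{proof}

\section{Conclusion of the proof}\label{conclusion}

\begin{prop}\label{unique}
There is $\vt_0(\beta)>0$ such that the following holds under \eqref{dom}, \eqref{sub} and $\vt\le\vt_0$. If \eqref{eq} has a power concave solution $u_0$, then $u_0$ is the only solution, and it is nondegenerate.
\end{prop}

\begin{proof}
It is enough to prove this for large indices along any sequence of data with $\vt\to0$, normalized by $t_*=1$. Let $u$ be any solution. The index $0$ refers to $u_0$, and objects without index refer to $u$. We let
\[
z=V-V_0,\qquad r=\nabla z,\qquad D=\|D^2z\|,\qquad\Theta=\cH(V_0)-\cH(V)=\frac{\gamma_0-\gamma}{2\vt}.
\]
By \eqref{two} and \eqref{basic},
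\begin{equation}\label{diff}
Lz=\tfrac12|r|^2+\Theta,\qquad\nabla\Theta=\gamma_0r-2\vt\Theta Q .
\end{equation}
By \eqref{odd} and \eqref{weight}, $\E(1+\gamma)|r|^2\le CD^2$. By Proposition \ref{hessian}, $\gamma_0\le C$.

\textbf{Step 1: Bounds on $\Theta$ and $|r|^2$.} We have $\E\Theta=-\frac12\|r\|^2$. By \eqref{diff}, \eqref{hardy} and Proposition \ref{structure}(iv),
\begin{equation}\label{varTheta}
\|\Theta-\E\Theta\|\le C\|\nabla\Theta\|\le C\big(\|r\|+\sqrt\vt\,\|r\|^2\big).
\end{equation}
Recall that $\cH(V)+V_1=W-(V-V_1)+\const$. So Proposition \ref{structure}(ii) shows that
\[
\cH(V)+V_1-\E_1V_1-\tfrac12I(1)
\]
is bounded in $L^1(\mu_1)$. The same holds with $V_0$ in place of $V$. Hence $\E_1|\Theta|\le C$ and, by (ii) again, $\mu(|\Theta|\le C)\ge\frac12$. With \eqref{varTheta} we get
\[
\|r\|^2\le C\big(1+\|r\|+\sqrt\vt\,\|r\|^2\big).
\]
Thus $\|r\|\le C$, and then $\|\Theta\|\le C\|r\|\le CD$.

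Testing \eqref{diff} with $|r|^2$ gives $\frac12\E|r|^4=2\,\E D^2z(r,r)-\E\Theta|r|^2$. Therefore $\||r|^2\|\le CD$ and $\|Lz\|\le CD$. Since $Q\cdot r=\Delta z+Lz$ and $Q_0=Q-r$, we obtain
\begin{equation}\label{Qr}
\|Q\cdot r\|\le(\sqrt n+C)D,\qquad\|Q_0\cdot r\|\le(\sqrt n+C)D .
\end{equation}

\textbf{Step 2: Uniqueness.} We insert $H_0=A_0-\vt Q_0\otimes Q_0$ and \eqref{diff} in \eqref{two}:
\begin{equation}\label{final}
D^2=\vt\|Q_0\cdot r\|^2-2\vt\,\E\Theta\,Q\cdot r+\E\big(\gamma_0|r|^2-A_0(r,r)\big).
\end{equation}
By \eqref{Qr} and \eqref{sub}, the first two terms on the right add up to at most $(1-\beta+o(1))D^2$.

Fix $\eta>0$. Let $Z$ be the set where $\gamma_0>1+\eta$ or where $A_0$ has an eigenvalue smaller than $1-\eta$. By Propositions \ref{structure}(i) and \ref{hessian}, $\mu_0(Z)\to0$. By Proposition \ref{structure}(ii), used for $u_0$ and then for $u$, $\mu(Z)\to0$. We apply Proposition \ref{structure}(iii) to each $r_i$ and use $A_0\ge0$. The last term of \eqref{final} is then at most
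\[
2\eta\|r\|^2+C\,\E\one_Z|r|^2\le(C\eta+o(1))D^2,
\]
with $C$ independent of $\eta$. For small $\eta$ we get $D=0$. So $r=0$ and $u$ is a multiple of $u_0$. As $p>1$, $u=u_0$.

\textbf{Step 3: Nondegeneracy.} Let $\zeta\in H_0^1(\Omega)$ solve $(-\Delta+\lambda-pu^{p-1})\zeta=0$. In $\Omega\cap\{x_i>0\}$, the function $-\partial_iu$ is a positive solution of the same equation, and it does not vanish identically on the boundary. The first Dirichlet eigenvalue of the operator in this half-domain is therefore positive, and the part of $\zeta$ which is odd in $x_i$ vanishes. So $\zeta$ is even.

The function $z=\zeta/u$ is regular, and $Lz=\Theta:=\gamma z$. With $r=\nabla z$ we have $\nabla\Theta=\gamma r-2\vt\Theta Q$. Since $\E\gamma z=0$ and $\gamma\le C$, Proposition \ref{structure}(iv) gives $\|\Theta\|\le C\|r\|$. Hence \eqref{Qr} holds with $Q_0=Q$, and so does \eqref{final}, by \eqref{bochner}. Step 2 shows that $z$ is constant, hence zero.
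\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\varepsilon=4\vt_0$ and $\bar p=1+\min(\varepsilon,\tau/n)$. Fix $\Omega$ and $\lambda$. For $p\in[1,\bar p]$, consider the positive minimizers $v$ of $\int(|\nabla v|^2+\lambda v^2)$ on the unit sphere of $L^{p+1}$. For $p>1$ they are multiples of solutions of \eqref{eq} of Morse index one. Since $\bar p$ is subcritical, the pairs $(p,v)$ form a compact subset of $[1,\bar p]\times\cU$ for the $C^2(\overline\Omega)$ topology.

Let $\mathcal P$ be the set of $p\in[1,\bar p]$ for which some minimizer satisfies
\begin{equation}\label{strict}
H+\tfrac{p-1}6\,Q\otimes Q>0\quad\text{in }\Omega .
\end{equation}
For $p>1$ this means that $D^2u^{-(p-1)/3}>0$. The first eigenfunction is log-concave by \cite{BL}, so $1\in\mathcal P$ by Lemma \ref{rank}. By compactness and the same lemma, $\mathcal P$ is closed.

If $p\in\mathcal P$, the minimizer is unique, by Proposition \ref{unique} or, when $p=1$, by the simplicity of $\lambda_1$. The minimizers for nearby exponents are then close to it in $C^2(\overline\Omega)$. They satisfy \eqref{strict} near $\partial\Omega$ by \eqref{bdry}, and elsewhere by continuity. So $\mathcal P$ is also open, and $\mathcal P=[1,\bar p]$. The theorem now follows from Proposition \ref{unique}.
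\end{proof}

\section{Technical results}\label{tech}

\subsection{Integral identities}

\begin{lemma}
Let $v\in\cU$, let $z$ be regular and let $r=\nabla z$. Then
\begin{equation}\label{bochner}
\|Lz\|^2=\|D^2z\|^2+\E H(r,r).
\end{equation}
If $z=V-V'$ with $v'\in\cU$, and if $\Theta=\cH(V')-\cH(V)$ satisfies $\nabla\Theta\in L^2(\mu)$, then
\begin{equation}\label{two}
Lz=\tfrac12|r|^2+\Theta,\qquad\|D^2z\|^2+\E H'(r,r)=\E\,r\cdot\nabla\Theta .
\end{equation}
\end{lemma}

\begin{proof}
The vector field $e^{-V}\big((D^2z)r+(Lz)r\big)$ is $O(d)$. Its divergence is
\[
e^{-V}\big(|D^2z|^2+H(r,r)-(Lz)^2\big),
\]
which proves \eqref{bochner}. The first identity in \eqref{two} is a direct computation. It gives $\|Lz\|^2=\E D^2z(r,r)+\E\,r\cdot\nabla\Theta$. We conclude with \eqref{bochner} and $H-D^2z=H'$.
\end{proof}

For a field $k$ of symmetric matrices we let $\delta k=kQ-\dv k$. If $k$ is Lipschitz with compact support, then $\E\,\delta k\cdot X=\E\,k:\nabla X$ for every smooth vector field $X$.

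\begin{lemma}
Let $M$ be a smooth field of symmetric matrices in $\Omega$ and let $\kappa\in\RR$. Assume that $k=(\kappa\,\Id-M)_+$ has compact support. Then
\begin{gather}
\E|\nabla k|^2\le-\E\,k:LM,\label{proj}\\
\|\delta k\|^2\le\E|\nabla k|^2+\E\tr(k^2H),\label{hodge}\\
|\dv k|^2\le\tfrac{n+1}2|\nabla k|^2 .\label{symdiv}
\end{gather}
\end{lemma}

\begin{proof}
The positive part is the orthogonal projection on the convex cone of nonnegative matrices. So $k$ is Lipschitz, and $|\partial_jk|^2\le-\partial_jk:\partial_jM$ almost everywhere. This gives \eqref{proj}.

For a Lipschitz vector field $X$ with compact support, two integrations by parts give
\[
\E(Q\cdot X-\dv X)^2=\E\sum_{i,j}\partial_iX_j\,\partial_jX_i+\E H(X,X).
\]
Summing over the columns of $k$ gives \eqref{hodge}. Finally, by the Cauchy--Schwarz inequality,
\[
\Big(\sum_j\partial_jk_{ij}\Big)^2\le\frac{n+1}2\Big((\partial_ik_{ii})^2+2\sum_{j\ne i}(\partial_jk_{ij})^2\Big).
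\]
We sum over $i$ and use the symmetry of $k$ to get \eqref{symdiv}.
\end{proof}

\subsection{A constant rank lemma}

We use the theorem of Korevaar--Lewis \cite{KL}, in the form recalled in \cite[Section 2]{GMS}. Let $w$ be a smooth convex solution of $\Delta w=b(w,\nabla w)$ in a connected open set, with $b$ smooth. If $b>0$ and $bb_{ww}\le2b_w^2$ along the solution, then $D^2w$ has constant rank.

\begin{lemma}\label{rank}
Let $u$ solve \eqref{eq}, or let $p=1$ and let $u$ be the first eigenfunction. If $H+\frac{p-1}6Q\otimes Q$ is nonnegative in $\Omega$, then it is positive definite in $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{bdry} it is enough to show that the rank is constant. For $p=1$ we apply the theorem to $\Delta V=\frac12|\nabla V|^2+2\lambda_1$.

For $p>1$ we let $a=(p-1)/3$ and $w=u^{-a}$. Then $w$ is convex, and
\[
\Delta w=b:=b_1+b_2-b_3,\qquad b_1=\Big(1+\frac1a\Big)\frac{|\nabla w|^2}w,\quad b_2=\frac a{w^2},\quad b_3=a\lambda w .
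\]
We have $wb_w=-(b_1+2b_2+b_3)<0$ and $w^2b_{ww}=2b_1+6b_2$. Hence
\[
w^2(2b_w^2-bb_{ww})\ge2(b_1+2b_2)^2-2(b_1+b_2)(b_1+3b_2)=2b_2^2>0 .
\]
It remains to see that $\Delta w>0$. Suppose that $\Delta w(x_0)=0$. By convexity, $D^2w$ and $\nabla\Delta w$ vanish at $x_0$, so $b_w\nabla w(x_0)=0$. Thus $x_0$ is a maximum point of $u$, and $b=0$ gives $u(x_0)^{p-1}=\lambda$. Then $\Delta u\ge0$ in $\Omega$, which is impossible.
\end{proof}

\end{document}
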